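\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{microtype}
\usepackage[colorlinks=true,linkcolor=blue,urlcolor=blue,citecolor=blue]{hyperref}
\usepackage{enumitem}

\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Int}{int}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\setlist{itemsep=3pt,topsep=5pt}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\title{Single Word Values in Diffeomorphism Groups of Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
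\begin{abstract}
Let $w$ be an element of a free group that is not a proper power, and let $n\ge3$. We prove that every smooth diffeomorphism of $S^n$ isotopic to the identity is a single value of $w$, except possibly when it has order two or three. Hence the values of a word cover a neighborhood of the identity if and only if the word is not a proper power. The proof uses an ordering of the one-relator group defined by $w$ to build a finite graph, along which a value of $w$ can be changed arbitrarily inside one ball. We then realize this graph on the sphere so that, outside the ball, the value agrees with a conjugate of the target. The main theorem also holds for homeomorphisms.
\end{abstract}

\section{Introduction and main result}\label{sec:introduction}

Let $w$ be an element of the free group $F_d$. For a group $G$, write
$$
 w(G)=\{w(g_1,\ldots,g_d):g_1,\ldots,g_d\in G\}
$$
for its set of values. We call $w$ a \emph{proper power} if $w=v^m$ for some $v\in F_d$ and $m\ge2$; this includes $w=1$. The identity component $\Diff_0(S^n)$ of the group of smooth diffeomorphisms of the sphere is simple, so each of its elements is a finite product of values of any nontrivial word and their inverses. We determine the words for which one value is enough, up to elements of very small order.

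\begin{theorem}\label{thm:main}
Let $n\ge3$, and suppose that $w\in F_d$ is not a proper power. For every $f\in\Diff_0(S^n)$ whose order is not $2$ or $3$, there exist $g_1,\ldots,g_d\in\Diff_0(S^n)$ such that
$$
 w(g_1,\ldots,g_d)=f.
$$
All but one of the $g_i$ can be chosen in a common conjugate of $SO(n+1)$.
\end{theorem}

\begin{corollary}\label{cor:equivalence}
For $G=\Diff_0(S^n)$, $n\ge3$, and $w\in F_d$, the following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item $w$ is not a proper power;
\item $w(G)$ contains every element of infinite order;
\item $w(G)$ contains a neighborhood of the identity.
\end{enumerate}
\end{corollary}

Neither the dimension nor the exceptional set depends on $w$. The theorem applies, for example, to all Engel words, to words arbitrarily deep in the derived series, and to $x^py^q$ for $pq\ne0$. We do not know whether the elements of order two and three are true exceptions.

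Our starting point is Zeng's theorem that every smooth vector field on a closed manifold is a single Lie bracket \cite{Zeng}. As that paper points out, its argument gives no factorization of diffeomorphisms. For the commutator word, Burago, Ivanov, and Polterovich \cite{BIP} and Tsuboi \cite{Tsuboi08} showed that four values suffice in $\Diff_0(S^n)$. Haller, Rybicki, and Teichmann \cite{HRT} showed that three suffice near the identity, with smoothly varying factors. For homeomorphisms, Tsuboi \cite{Tsuboi13} proved that every element of $\Homeo_0(S^n)$ is one commutator. Bhat and Vlamis \cite{BV} treated products of powers and posed the problem of characterizing the words of width one in this group. Theorem~\ref{thm:homeo} below answers their problem for $n\ge3$, apart from the same elements of order two and three.

These questions belong to the general theory of word maps; see \cite{KKP}. Its main results include Borel's dominance theorem \cite{Borel} and, for finite simple groups, the Ore conjecture \cite{LOST} and the Waring theorem \cite{LST}. The closest relative of Theorem~\ref{thm:main} is the theorem of Lyndon, Dougherty, and Mycielski \cite{DM} that a word which is not a proper power represents every permutation of an infinite set. In that setting the variables can be defined one point at a time.

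The difficulty in the smooth category is to stop after finitely many corrections. Changing one variable on a ball changes the value of $w$ once for each occurrence of that variable. Correcting the unwanted changes creates new ones, and an infinite sequence of corrections on shrinking balls does not converge smoothly.

The proof has two parts. First, we construct a finite graph along which all unwanted changes cancel (Section~\ref{sec:graph}). If the variables move disjoint balls as this graph prescribes, the value $g$ of $w$ can be changed arbitrarily in one of the balls (Section~\ref{sec:transport}). The ordering of relator cycles and the Euler characteristic count used here are adapted from the proofs of Wise's $w$-cycles conjecture by Helfer and Wise \cite{HW} and by Louder and Wilton \cite{LW}.

Second, we control $g$ outside that ball. Section~\ref{sec:model} realizes the graph by a ping-pong construction in which no orbit of $g$ has more than three consecutive points outside the ball. Section~\ref{sec:target} shows that this part of $g$ occurs in a conjugate of every target $f$ with $f^2\ne\id$ and $f^3\ne\id$. Section~\ref{sec:completion} completes the proof, and Section~\ref{sec:consequences} gives two consequences.

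From now on $n\ge3$ and $G=\Diff_0(S^n)$. A \emph{ball} is a smoothly embedded closed $n$-ball. A \emph{cap} of a ball $D$ is a subset which, in some boundary chart identifying an open part of $D$ with an open part of $\{y_n\ge0\}$, is equal to
$$
 K=\{(y',y_n):0\le y_n\le1-|y'|^2\}.
$$
We use general position and the disc theorem \cite[Chapters~3 and~8]{Hirsch}. The latter says that two systems of $N$ disjoint orientation-preserving embeddings of a ball in a connected oriented $n$-manifold differ by a compactly supported ambient isotopy. It holds in the same way for systems of disjoint caps of a ball.

If $h\in G$ is supported in the interior of a ball $B$, then $h\in\Diff_c(\Int B)_0$. Indeed, restriction to a ball slightly larger than $S^n\setminus\Int B$ fibers $G$ over a space of embeddings homotopy equivalent to $SO(n+1)$. The rotations make this fibration surjective on $\pi_1$, so its fiber is connected. Our one analytic input is that \emph{every element of $\Diff_c(\mathbb R^n)_0$ is a product of two commutators} \cite{BIP,Tsuboi08}.

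We first dispose of proper powers. Given $m\ge2$, let $N\ge3$ be a multiple of $m$. On $S^n\subset\mathbb C\times\mathbb R^{n-1}$, let $R$ rotate the coordinate $z\in\mathbb C$ by $2\pi/N$, and let $\psi_s$ be the gradient flow of $\operatorname{Re}z^N$. For $s>0$, the map $f=R\psi_s$ has infinite order and exactly one attracting periodic orbit, namely $\{z^N=1\}$. If $f=h^m$, then $h$ commutes with $f$, so it acts on this orbit as some power $f^a$. This gives $am\equiv1\pmod N$, which is impossible. Taking $N$ large and then $s$ small brings $f$ arbitrarily close to the identity. Thus each of (ii) and (iii) in Corollary~\ref{cor:equivalence} implies (i).

The set $w(G)$ is invariant under conjugation, and it does not change if we conjugate $w$ or invert a variable. So assume that $w$ is cyclically reduced and not a proper power, and fix a variable $x$ occurring in it. If $x^{\pm1}$ occurs only once, set the other variables equal to $\id$ and solve for $x$. Sections~\ref{sec:graph}--\ref{sec:completion} concern the case of $t\ge2$ occurrences.

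\section{A finite graph adapted to the word}\label{sec:graph}

Write $w=w_L\cdots w_1$ as a product of letters, so that $w_1$ acts first, and take indices modulo $L$. All graphs have directed edges named by the variables. A graph is \emph{folded} if each vertex has at most one incoming and one outgoing edge with a given name. We write $zs=s'$ and $z^{-1}s'=s$ if a $z$-edge runs from $s$ to $s'$.

For a folded graph $\Sigma$, let $\widetilde\Sigma$ have vertices $(s,i)$, where $s$ is a vertex of $\Sigma$ and $i\in\mathbb Z/L$. It has an \emph{arrow in position $i$} from $(s,i-1)$ to $(w_is,i)$ whenever $w_is$ is defined. The components of $\widetilde\Sigma$ are directed paths or cycles, which we call \emph{strands}. Suppose that the $x$-edges of $\Sigma$ carry \emph{labels} in a group. The \emph{holonomy} of a directed path in $\widetilde\Sigma$ is the product, from right to left, of the labels it passes, a label being inverted when its edge is crossed backward.

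We use three classical facts about $\Gamma=F_d/\langle\!\langle w\rangle\!\rangle$.
\begin{itemize}
\item The variables other than $x$ freely generate a subgroup of $\Gamma$ (Magnus; see \cite{LS}).
\item No nonempty proper subword of a cyclic permutation of $w$ is trivial in $\Gamma$ \cite{Weinbaum}.
\item Since $w$ is not a proper power, $\Gamma$ is locally indicable \cite{Brodskii,Howie}, and therefore has a total order invariant under right multiplication \cite{BH}.
\end{itemize}
Let $\mathcal C$ be the Cayley graph of $\Gamma$, with edges $s\to zs$. Its strands are cycles of length $L$, called \emph{cells}. By the second fact, each cell embeds in $\mathcal C$, and each $x$-edge lies on exactly $t$ cells, one for each occurrence of $x^{\pm1}$. The right action of $\Gamma$ is free and transitive on cells, so the cells have an invariant total order. This action is also transitive on $x$-edges. Hence each cell has a \emph{low edge}, at which it is the least of the $t$ cells, and a different \emph{high edge}, at which it is the greatest. Their two positions in $w$ are the same for all cells.

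Permute $w$ cyclically, and invert $x$ if necessary, so that the high edge is in position $L$ and $w_L=x$. Then
\begin{equation}\label{eq:word}
 w=x^{\eps_t}\gamma_t\cdots x^{\eps_1}\gamma_1,\qquad \eps_i=\pm1,\quad \eps_0:=\eps_t=1,
\end{equation}
where the $\gamma_i$ are reduced words, possibly empty, in the other variables. Cyclic reduction gives $\gamma_i\ne1$ whenever $\eps_{i-1}=-\eps_i$. Let $j_i$ be the position of $x^{\eps_i}$, and put $j_0=0$.

\begin{proposition}[The graph]\label{prop:graph}
There is a finite folded graph $\Sigma$, with two distinct vertices $o^+$ and $o^-$, having the following properties.
\begin{enumerate}[label=(\alph*)]
\item Deleting the $x$-edges leaves a forest.
\item Every strand is a path with at most two arrows in position $L$.
\item No $x$-edge ends at $o^+$ or starts at $o^-$. For $1\le i\le t$, call $(o^{\eps_i},j_i)$ a \emph{source} and $(o^{-\eps_i},j_i-1)$ a \emph{sink}. A strand containing a source or a sink has no arrow in position $L$. Exactly one strand $\sigma_0$ contains both, and it runs from $(o^+,0)$ to $(o^-,L-1)$.
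\item If $k$ is a product of two commutators in any group, the $x$-edges can be labeled in that group so that $\sigma_0$ has holonomy $k$ and all other strands have trivial holonomy.
\end{enumerate}
\end{proposition}

We build $\Sigma$ from pieces of an auxiliary graph. Fix a cell $c_0$ with low edge $a$ and high edge $b$. Call the other $t-1$ cells through $a$ \emph{upper}, and the other $t-1$ cells through $b$ \emph{lower}. Upper cells are greater than $c_0$, and lower cells are smaller. Thus no upper cell contains $b$ and no lower cell contains $a$.

Take a copy of $c_0$. Attach a separate copy of each upper cell along $a$ and of each lower cell along $b$. Then fold: repeatedly identify two edges with the same name and the same initial or terminal vertex. This gives a finite folded graph $Y$ with a map to $\mathcal C$. Folding does not decrease Euler characteristic, so
\begin{equation}\label{eq:euler}
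 \chi(Y)\ge-(2t-2).
\end{equation}
The $2t-1$ cycles embed in $Y$, cover it, and give strands which we call \emph{principal}. Every arrow over $a$ or $b$ belongs to a principal strand.

\begin{lemma}[Other strands are short]\label{lem:short}
A directed walk in a nonprincipal strand of $Y$ passes position $L$ at most once.
\end{lemma}

\begin{proof}
Suppose a walk in a nonprincipal strand $\sigma$ passes position $L$ twice. Let $T$ be the union of $\sigma$ and the principal strands. Each vertex or arrow of $T$ maps into a cell, which we call its height. Since cells embed in $\mathcal C$, different vertices or arrows over the same vertex or edge of $Y$ have different heights. Over each vertex and each edge of $Y$, mark the preimage in $T$ of least height. Then $\chi(Y)$ is the number of marked vertices minus the number of marked arrows.

An arrow adjacent to a marked vertex is marked, so the marked set is open in $T$. A component of it that is an open arc contributes $-1$ to $\chi(Y)$. A full cycle, or an arc containing one end of a strand, contributes $0$.

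The arrows in the low position are all marked. At most one principal strand is entirely marked: the upper ones are unmarked over $a$, while $c_0$ and all but one of the lower ones are unmarked over $b$. The principal strands therefore contribute at most $-(2t-2)$.

An arrow of $\sigma$ in position $L$ is unmarked, because a principal arrow lies over the same edge and has smaller height. Between its two visits to position $L$, the walk passes the low position. Hence $\sigma$ is not entirely marked and contains a marked open arc. It follows that $\chi(Y)\le-(2t-1)$, contrary to \eqref{eq:euler}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:graph}]
Let $Y_0\subset Y$ be $c_0$ with the open edges $a,b$ removed. Form $Y_+$ by adding to $Y_0$ the upper cycles with $a$ removed, and $Y_-$ by adding the lower cycles with $b$ removed. The definition of low and high edges gives
\begin{equation}\label{eq:absent}
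\begin{gathered}
 \text{the low edge of an upper cycle lies in neither $Y_0$ nor $Y_-$,}\\
 \text{the high edge of a lower cycle lies in neither $Y_0$ nor $Y_+$.}
\end{gathered}
\end{equation}
The graph $\Sigma$ will consist of copies of $Y_0,Y_+,Y_-$, called \emph{sheets}, joined by copies of $a$ and $b$, called \emph{bridges}. Each bridge is attached at the copies of its own endpoints. We direct the bridges, and read their labels, in the direction in which $c_0$ crosses them.

Write $k=k_2k_1$ with $k_i=q_i^{-1}p_i^{-1}q_ip_i$. Start with four chains of bridges. The $j$th bridge of chain $m$ runs from a sheet $X_{m,j-1}$ to a sheet $X_{m,j}$, and has the following type and label:
$$
\begin{array}{c|ccccc}
 \text{type}&a&b&a&b&a\\ \hline
 \text{chain }0&k\\
 \text{chain }1&k^{-1}&1&k_1&1&k_2\\
 \text{chain }2&k_1^{-1}&p_1&q_1&p_1^{-1}&q_1^{-1}\\
 \text{chain }3&k_2^{-1}&p_2&q_2&p_2^{-1}&q_2^{-1}
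\end{array}
$$
Chain $0$ has holonomy $k$, and the others have trivial holonomy. Identify sheets as follows, where $m=2,3$:
$$
\begin{array}{ll}
 X_{0,1}=X_{1,0},\quad X_{1,3}=X_{2,0},\quad X_{1,5}=X_{3,0},\quad X_{m,5}=X_{m,2}
   &\quad\text{(copies of $Y_+$)},\\[2pt]
 X_{m,4}=X_{m,1}&\quad\text{(copies of $Y_-$)}.
\end{array}
$$
All remaining sheets are copies of $Y_0$, and edges within sheets have label $1$. The graph does not depend on $k$. Inspection of the list shows:
\begin{enumerate}[label=(\arabic*)]
\item Each sheet has at most one incoming and one outgoing bridge of each type. The maximal directed sequences of bridges of alternating type are the four chains.
\item Each $Y_+$ sheet has an incoming and an outgoing $a$-bridge with mutually inverse labels. Each $a$-bridge has exactly one end in a $Y_+$ sheet.
\item The same holds for $Y_-$ sheets and $b$-bridges, except that the two $b$-bridges of chain $1$ have no end in a $Y_-$ sheet.
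\end{enumerate}
By (1), $\Sigma$ is folded. It maps to $Y$ and hence to $\mathcal C$, so Magnus's theorem gives (a).

For (b) and (d), sort the strands by their images in $\widetilde Y$. A strand over a nonprincipal strand crosses no bridge, and Lemma~\ref{lem:short} applies to it. A strand over a principal strand that crosses no bridge has length less than $L$. A strand over $c_0$ that crosses a bridge follows one of the four chains, and its arrows in position $L$ are the $b$-bridges of that chain. Let $\sigma_0$ be the strand following chain $0$.

Consider a strand over an upper cycle that crosses a bridge. By (2), it runs through a $Y_+$ sheet and crosses both $a$-bridges of that sheet, whose labels cancel. At each end it enters a sheet of type $Y_0$ or $Y_-$, where by \eqref{eq:absent} it stops before the low position. So it has trivial holonomy, one arrow in the low position, and therefore at most two in position $L$. In the same way, (3) shows that a strand over a lower cycle has trivial holonomy and at most one arrow in position $L$. This proves (b) and (d).

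Let $o^+$ be the terminal vertex of $b$ in $X_{0,0}$, and $o^-$ the initial vertex of $b$ in $X_{0,1}$. No $b$-bridge is attached to either sheet. Hence no $x$-edge ends at $o^+$ or starts at $o^-$, and $\sigma_0$ runs from $(o^+,0)$ to $(o^-,L-1)$. For $i<t$, the $i$th source and sink lie over the lower cycle that crosses $b$ in position $j_i$. This cycle avoids $a$, and its high edge is missing from both sheets. Their two strands thus stay in different sheets and have no arrow in position $L$. Different values of $i$ give different cycles, which proves (c).
\end{proof}

\section{Exact modification in one ball}\label{sec:transport}

Fix a ball $B$. A \emph{realization} of $\Sigma$ assigns an element of $G$ to each variable, and an orientation-preserving embedding $\varphi_s:B\to S^n$ to each vertex. The balls $B_s=\varphi_s(B)$ must be disjoint, and
$$
 z\circ\varphi_s=\varphi_{s'}\qquad\text{whenever }zs=s'\text{ in }\Sigma.
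$$
For $k\in\Diff_c(\Int B)_0$, let $k_s\in G$ be $\varphi_sk\varphi_s^{-1}$, extended by the identity.

\begin{lemma}[Finite transport of labels]\label{lem:transport}
Let $g$ be the value of $w$ in a realization of $\Sigma$, and let $k\in\Diff_c(\Int B)_0$. By changing only $x$, one obtains a value of $w$ that is conjugate in $G$ to $g\,k_{o^+}$.
\end{lemma}

\begin{proof}
Since $k$ is a product of two commutators, Proposition~\ref{prop:graph}(d) provides labels $\lambda(e)\in\Diff_c(\Int B)_0$. Write $e^-$ and $e^+$ for the initial and terminal vertices of an $x$-edge $e$, and put
$$
 x'=x\prod_e\lambda(e)_{e^-}.
$$
Let $w_i'$ be the letter $w_i$ with $x'$ in place of $x$. Let $h(s,i)$ be the holonomy from the beginning of the strand through $(s,i)$ to that vertex, and set $h_i=\prod_sh(s,i)_s$. In particular $h_L=h_0$. We claim that
\begin{equation}\label{eq:gauge}
 w_i'h_{i-1}=h_iw_i\quad(1\le i<L),\qquad w_L'h_{L-1}=h_0w_Lk_{o^-}.
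\end{equation}
If $w_is$ is defined, the identity on $B_s$ is the definition of holonomy. Let $p$ lie outside all such balls. Then $w_i'=w_i$ at $p$ and at $h_{i-1}(p)$. If $w_i(p)$ lies in some $B_{s'}$, then $(s',i)$ begins a strand; so $h_i$ fixes $w_i(p)$ in every case. If $p$ lies in some $B_s$, then $(s,i-1)$ ends a strand, and $h(s,i-1)$ is the holonomy of that whole strand. This is trivial except at $(o^-,L-1)$, where it is $k$. This proves \eqref{eq:gauge}.

Put $u=w_{L-1}\cdots w_1$. The strand $\sigma_0$ gives $u\varphi_{o^+}=\varphi_{o^-}$. Composing the identities \eqref{eq:gauge}, we obtain
$$
 w_L'\cdots w_1'h_0=h_0\,x\,k_{o^-}u=h_0\,g\,k_{o^+}.
$$
\end{proof}

\section{Realizing the graph on the sphere}\label{sec:model}

Let $g\in G$ and let $D\subset S^n$ be a ball. Call $(g,D)$ \emph{admissible} if $D\cap gD$ is a disjoint union of finitely many caps $V_e$ of $D$, indexed by $e\in I_1\sqcup I_2$, such that the sets $W_e=g^{-1}V_e$ are also caps of $D$ and
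\begin{equation}\label{eq:admissible}
 V_e\cap W_{e'}=\emptyset\qquad\text{unless }e\in I_1\text{ and }e'\in I_2.
\end{equation}

\begin{proposition}[An admissible value]\label{prop:model}
There are a realization of $\Sigma$ and a ball $H^+\subset\Int B_{o^+}$ such that all variables other than $x$ are rotations and the value $g$ of $w$ makes $(g,S^n\setminus\Int H^+)$ admissible.
\end{proposition}

\begin{proof}
\emph{Vertices and arcs.}
Let the variables other than $x$ freely generate a subgroup $\Phi$ of $SO(3)\subset SO(n+1)$. The fixed set of each nontrivial element of $\Phi$ has codimension two. In each tree of the forest in Proposition~\ref{prop:graph}(a), place one vertex at a point of $S^n$ with trivial stabilizer, using different $\Phi$-orbits for different trees. Place the remaining vertices as the edges dictate. Then
\begin{equation}\label{eq:coincidence}
\begin{gathered}
 \text{if $\gamma_i(s)=s'$ in $S^n$ for vertices $s,s'$, then a directed path}\\
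 \text{in $\widetilde\Sigma$ spelling $\gamma_i$ joins $(s,j_{i-1})$ to $(s',j_i-1)$.}
\end{gathered}
\end{equation}

For each $x$-edge $e$ and each sign, choose an embedded arc $\ell_e^\pm$ from $o^\pm$ to $e^\pm$, geodesic near its endpoints. Since $n\ge3$, generic choices have two properties. Arcs of the same sign meet only at $o^\pm$. Moreover, for all $i,e,e'$, the arcs
\begin{equation}\label{eq:arcs}
 \gamma_i(\ell_e^{\eps_{i-1}})\quad\text{and}\quad\ell_{e'}^{-\eps_i}
\end{equation}
meet only in common endpoints. General position applies even when the same arc occurs twice in \eqref{eq:arcs}: in that case $\gamma_i\ne1$, and a generic arc avoids $\Fix\gamma_i$.

Choose $\eta>0$ so that distinct vertices are more than $3\eta$ apart and each $\ell_e^\pm$ meets the $2\eta$-ball about $o^\pm$ in a single radius. Choose $0<\delta<\eta$ so small that a point within $\delta$ of both arcs in \eqref{eq:arcs} is within $\eta$ of a common endpoint. We also require each $e^\pm$ to be at distance more than $\delta$ from the other arcs of its sign.

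Let $B_s$ be the round ball of radius $\delta/2$ about $s$. Using the forest again, choose isometries $\varphi_s$ from a fixed round ball onto the $B_s$ that are compatible with all edges other than $x$-edges. Let $H^\pm$ be the ball of radius $\delta/4$ about $o^\pm$, and put $D^\pm=S^n\setminus\Int H^\pm$.

\emph{A first choice of $x$.}
For each sign, thicken the arcs to disjoint caps $U_e^\pm$ of $D^\pm$. We take $U_e^\pm$ within $\delta$ of $\ell_e^\pm$ and containing $B_{e^\pm}$ in its interior. In polar coordinates $(r,\theta)$ on the $2\eta$-ball about $o^\pm$, we take it to be $\{r\ge\delta/4,\ \theta\in\Theta_e^\pm\}$ for a small disc $\Theta_e^\pm\subset S^{n-1}$.

There are balls $D_1,D_2\subset\mathbb R^n\subset S^n$ whose intersection consists of disjoint horizontal translates $K_e$ of $K$, each a cap of both balls. Indeed, take $D_1$ in the upper half-space with a large flat bottom. Let $D_2$ be bounded above by a graph that is positive exactly over the bases of the $K_e$, and agrees near them with the translates of $1-|y'|^2$. The disc theorem gives $h^\pm\in G$ with $h^+D_1=D^+$, $h^-D_2=D^-$, and $h^\pm K_e=U_e^\pm$. Then $x_0=h^+(h^-)^{-1}$ satisfies
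$$
 x_0(D^-)\cap D^+=\bigcup_eU_e^+,\qquad x_0(U_e^-)=U_e^+.
$$
After composing with diffeomorphisms supported in the interiors of the $U_e^+$, we also have $x_0\varphi_{e^-}=\varphi_{e^+}$. This is a realization of $\Sigma$. Let $u_0$ be the resulting value of $w_{L-1}\cdots w_1$.

\emph{Narrowing the caps.}
Choose $\theta_e^+\in\Int\Theta_e^+$. The images under $u_0$ of the radial segments $[\delta/4,\eta]\times\{\theta_e^+\}$ are smooth arcs avoiding $o^-$. Their directions from $o^-$ form a null set, as $n-1\ge2$. Choose $\theta_e^-\in\Int\Theta_e^-$ outside this set.

Let $\psi^\pm_\tau$ be a flow on $S^{n-1}$ that maps each $\Theta_e^\pm$ into itself for $\tau\ge0$ and contracts it to $\theta_e^\pm$. Let $\beta\ge0$ be smooth, supported in $(0,2\eta)$, and equal to $1$ on $[\delta/4,\eta]$. Put
$$
 \nu^\pm(r,\theta)=(r,\psi^\pm_{\tau\beta(r)}\theta),\qquad
 x=\nu^+x_0(\nu^-)^{-1},\qquad V_e^\pm=\nu^\pm U_e^\pm\subset U_e^\pm.
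$$
Let $N^\pm$ be the closed $\eta$-ball about $o^\pm$. For large $\tau$, the sets $V_e^\pm\cap N^\pm$ are close to the chosen radial segments. We fix $\tau$ so that
\begin{equation}\label{eq:narrow}
 u_0(V_e^+\cap N^+)\cap V_{e'}^-\cap N^-=\emptyset\qquad\text{for all }e,e'.
\end{equation}
The new $x$ still gives a realization. For $\eps=\pm1$ it satisfies
\begin{equation}\label{eq:pingpong}
 x^\eps(V_e^{-\eps})=V_e^\eps,\qquad
 x^\eps(D^{-\eps})\subset Z^\eps:=H^\eps\cup\bigcup_eV_e^\eps.
\end{equation}

Write $g=xu$ for the value of $w$. Since $u\varphi_{o^+}=\varphi_{o^-}$, we have $uD^+=D^-$. Thus $D^+\cap gD^+$ is the union of the caps $V_e=V_e^+$, and $W_e=u^{-1}V_e^-$ is a cap of $D^+$. Each $x$-edge carries exactly one arrow in position $L$. Put $e$ in $I_1$ or $I_2$ according as this is the first or the second such arrow on its strand. By Proposition~\ref{prop:graph}(b), these are the only possibilities.

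\emph{Verification of \eqref{eq:admissible}.}
Let $p_0\in V_e\cap W_{e'}$. Following \eqref{eq:word}, put
$$
 q_i=\gamma_i(p_{i-1}),\qquad p_i=x^{\eps_i}(q_i),
$$
so that $q_t\in V_{e'}^-$. Call $i$ a \emph{contact} if $p_{i-1}\in Z^{\eps_{i-1}}$ and $q_i\in Z^{-\eps_i}$. At a contact, the choice of $\delta$ gives vertices $s_{i-1}$ and $s_i'=\gamma_i(s_{i-1})$ within $\eta$ of $p_{i-1}$ and $q_i$, respectively. Either $s_{i-1}=o^{\eps_{i-1}}$, or $p_{i-1}$ lies in a cap $V_c^{\eps_{i-1}}$ and $s_{i-1}=c^{\eps_{i-1}}$. The same alternative holds for $s_i'$ and $q_i$, with the sign $-\eps_i$.

Let $m$ be the first contact with $s_m'=o^{-\eps_m}$, or let $m=t$ if there is none. By induction using \eqref{eq:pingpong}, we have $q_i\notin H^{-\eps_i}$ and $p_i\in Z^{\eps_i}$ for $1\le i<m$. Hence $m$ is a contact in either case.

Now work backward from $m$. Suppose that $1\le i<m$, that $i+1$ is a contact, and that $s_i\ne o^{\eps_i}$. Then $p_i\in V_c^{\eps_i}$ and $s_i=c^{\eps_i}$ for some $x$-edge $c$. So $q_i\in V_c^{-\eps_i}$, the index $i$ is a contact, and $s_i'=c^{-\eps_i}$ by the minimality of $m$. Thus an arrow joins $(s_i',j_i-1)$ to $(s_i,j_i)$. Together with \eqref{eq:coincidence}, this produces a directed path in $\widetilde\Sigma$ of length less than $L$. It starts at a source or at $(e^+,0)$, and it ends at a sink or at $(e'^-,L-1)$.

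The strands through $(e^+,0)$ and $(e'^-,L-1)$ have arrows in position $L$. By Proposition~\ref{prop:graph}(c), the path either is $\sigma_0$ or joins these two vertices. Suppose it is $\sigma_0$. Then $p_0\in N^+$ and $q_t\in N^-$. For $1\le i<t$, the points $q_i$ and $p_i$ are within $\eta$ of the ends of an $x$-edge, so they are fixed by $\nu^{-\eps_i}$ and $\nu^{\eps_i}$, respectively. Hence $q_t=u_0(p_0)$, contrary to \eqref{eq:narrow}.

Therefore $e$ and $e'$ carry consecutive arrows in position $L$ on one strand. This means that $e\in I_1$ and $e'\in I_2$.
\end{proof}

\section{Preparing the target diffeomorphism}\label{sec:target}

\begin{proposition}[Agreement on a ball]\label{prop:target}
Let $(g,D)$ be admissible, and let $f\in G$ satisfy $f^2\ne\id$ and $f^3\ne\id$. Then some conjugate of $f$ in $G$ agrees with $g$ on $D$.
\end{proposition}

\begin{proof}
Put $K_e=W_e$ for $e\in I_1$ and $K_e=V_e$ for $e\in I_2$. By \eqref{eq:admissible}, each $K_e$ is disjoint from every other cap in the two families $(V_c)$ and $(W_c)$. Enlarge it slightly to a cap $C_e$, by replacing $1-|y'|^2$ with $1+\kappa-|y'|^2$ in its chart. For small $\kappa>0$, the $C_e$ are pairwise disjoint and have the same disjointness property. The closure of $C_e\setminus K_e$ is a product $B^{n-1}\times[0,1]$. For $i=1,2$, set
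$$
 C_i=\bigcup_{e\in I_i}C_e,\qquad V_i=\bigcup_{e\in I_i}V_e,\qquad
 \Delta=\overline{D\setminus(C_1\cup C_2)},\qquad F_i=C_i\cap\Delta.
$$
Then $V_1\subset\Delta$ and $V_2\subset g\Delta$, and
\begin{equation}\label{eq:outer}
 C_1\cap gD=\emptyset,\qquad gC_2\cap D=\emptyset.
\end{equation}
Choose a ball $\Delta^+$ with $\Delta\subset\Delta^+\subset D\setminus\bigcup_eK_e$. It is disjoint from $g\Delta^+$, since a common point would lie in some $V_e$ and have its preimage in $W_e$.

Put $\Lambda=\Delta\cup g\Delta$, $X_1=gC_1$, and $X_2=C_2$. We have
$$
 X_1\cap\Lambda=gF_1\cup V_1,\qquad X_2\cap\Lambda=F_2\cup V_2.
$$
The rest of $X_1\cup X_2$ consists of disjoint \emph{handles} $B^{n-1}\times(0,1)$ with their ends on $\Lambda$. We conjugate $f$ in three steps.

\emph{Step 1: agreement on $\Delta$.}
There is a point $p$ fixed by neither $f^2$ nor $f^3$. Otherwise $f^6=\id$, and $S^n$ would be the union of the fixed sets of two nontrivial diffeomorphisms of finite order; but such sets are nowhere dense.

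The component $\Omega$ of $S^n\setminus\Fix f$ containing $p$ is invariant under $f$. This is a theorem of Brown and Kister \cite{BK}, with the following short proof. If $f\Omega\ne\Omega$, the map equal to $f$ on $\Omega$ and to the identity elsewhere is continuous. It has degree $0$ because it misses $\Omega$, and degree $2$ by counting preimages in $f\Omega$, a contradiction.

Let $J=\{-2,-1,2,3\}$. The points $f^jp$, $j\in J$, differ from $p$ and $fp$, and $f^{-1}p\ne f^2p$. Choose a ball $E\subset\Omega$ that contains $p$ and $fp$ in its interior and omits the points $f^jp$, $j\in J$. Let $U$ be a small ball about $p$, and let $h:\Delta^+\to U$ be an orientation-preserving diffeomorphism. The caps $V_e$ do not cover $\partial D$, so there is a ball $\Delta'$ disjoint from $D\cup gD$. By the disc theorem, $h$ extends to an element of $G$ that equals $fhg^{-1}$ on $g\Delta^+$ and maps $\Delta'$ onto $S^n\setminus\Int E$. Replacing $f$ by $h^{-1}fh$, we obtain $f=g$ on $\Delta$ and
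\begin{equation}\label{eq:far}
 \Bigl(\Fix f\cup\bigcup_{j\in J}f^j\Delta\Bigr)\cap(D\cup gD)=\emptyset,
 \qquad f^{-1}\Delta\cap f^2\Delta=\emptyset.
\end{equation}

\emph{Step 2: separating the handles.}
Keeping $f=g$ on $\Delta$, we arrange that
\begin{equation}\label{eq:separate}
 fX_2\cap(\Delta\cup X_1\cup X_2)=\emptyset,\qquad
 f^{-1}X_1\cap(g\Delta\cup X_1\cup fX_2)=\emptyset.
\end{equation}
Let $A_i$ be the union of the open core arcs of the handles in $X_i$. We first examine \eqref{eq:separate} for the compact sets $X_i'=(X_i\cap\Lambda)\cup A_i$. We have
$$
 f(X_2\cap\Lambda)\subset gF_2\cup f^2\Delta,\qquad
 f^{-1}(X_1\cap\Lambda)\subset F_1\cup f^{-1}\Delta.
$$
By \eqref{eq:outer} and \eqref{eq:far}, the first set misses $D\cup X_1$, the second misses $gD$, and they miss each other. A point $y\in A_1\cup A_2$ lies in no $f^j\Delta$ with $-2\le j\le3$. So $f^{\pm1}y$ lies neither in $\Lambda$ nor in the two sets just displayed.

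Consequently, every failure of \eqref{eq:separate} for the $X_i'$ is a coincidence $y'=fy$ with $y,y'\in A_1\cup A_2$, or $y'=f^2y$ with $y\in A_2$ and $y'\in A_1$. In both cases $y\ne y'$. These failures form a compact set of pairs. Cover it by the interiors of finitely many products $\alpha\times\alpha'$ of disjoint short subarcs. For each product in turn, move $\alpha'$ off $f\alpha$ or $f^2\alpha$, as appropriate, by a small diffeomorphism supported away from $\alpha\cup\Lambda$. This is possible because $n\ge3$. Sufficiently small moves preserve the disjointness already obtained and create no failures outside the chosen products. We obtain $\pi\in G$, fixing $\Lambda$ pointwise, such that \eqref{eq:separate} holds for the sets $\pi X_i'$.

Take a vector field that equals the inward radial field of the factor $B^{n-1}$ on each handle. Multiply it by a nonnegative smooth function vanishing exactly on $\Lambda$. Its flow $\xi_\tau$ fixes $\Lambda$ pointwise and, for large $\tau$, carries $X_i$ into any given neighborhood of $X_i'$. Thus \eqref{eq:separate} holds for the sets $\pi\xi_\tau X_i$. Replacing $f$ by $(\pi\xi_\tau)^{-1}f(\pi\xi_\tau)$ gives \eqref{eq:separate} itself.

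\emph{Step 3: agreement on the caps.}
We use the following identity. Suppose $\phi,\psi\in G$ agree on a set $Q$, and $r\in G$ is supported in an open set $O$ and satisfies $r(Q\cup X)\subset Q$. Then
$$
 \theta=(\psi r^{-1}\psi^{-1})(\phi r\phi^{-1})
$$
is supported in $\phi O\cup\psi O$, and $\theta\phi=\psi$ on $Q\cup X$. In our two applications, $X$ is a union of caps attached to $Q$ along their inner faces. Pushing them across these faces gives such an $r$ for every neighborhood $O$ of $X$.

First take $(\phi,\psi,Q,X)=(f,g,\Delta,X_2)$. By \eqref{eq:outer} and \eqref{eq:separate}, we can choose $\theta$ to fix $\Delta\cup X_1\cup X_2$ pointwise. Then $f_1=\theta f\theta^{-1}$ equals $g$ on $\Delta\cup C_2$. By the second part of \eqref{eq:separate}, the set $f_1^{-1}X_1=\theta f^{-1}X_1$ is disjoint from
$$
 \theta(f\Delta\cup fX_2\cup X_1)=gD.
$$
Now take $(\phi,\psi,Q,X)=(f_1^{-1},g^{-1},g(\Delta\cup C_2),X_1)$. Both $f_1^{-1}X_1$ and $g^{-1}X_1=C_1$ miss $gD$, so the resulting $\theta'$ can be chosen to fix $gD$ pointwise. Hence $\theta'f_1^{-1}\theta'^{-1}=g^{-1}$ on $gD$. Equivalently, $\theta'f_1\theta'^{-1}=g$ on $D$.
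\end{proof}

\section{Completion of the proof}\label{sec:completion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The identity is a value of every word, so assume $f\ne\id$. Then $f^2\ne\id$ and $f^3\ne\id$. Take the realization of Proposition~\ref{prop:model}, with value $g$. By Proposition~\ref{prop:target}, a conjugate $f'$ of $f$ agrees with $g$ outside $H^+$. The element $g^{-1}f'\in G$ is supported in $\Int B_{o^+}$, so it equals $k_{o^+}$ for some $k\in\Diff_c(\Int B)_0$.

Lemma~\ref{lem:transport} now gives a value of $w$ conjugate to $gk_{o^+}=f'$, and all variables other than $x$ are still rotations. Conjugating all the variables by one element of $G$ makes the value equal to $f$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:equivalence}]
Proper powers were treated in Section~\ref{sec:introduction}, and the theorem shows that (i) implies (ii). To obtain (iii), it remains to exclude orders two and three near the identity. If $f$ is sufficiently $C^1$-close to $\id$, the map $p\mapsto f(p)-p\in\mathbb R^{n+1}$ is $\frac14$-Lipschitz. The displacements $v_j=f^{j+1}p-f^jp$ then satisfy $|v_{j+1}-v_j|\le|v_j|/4$. Neither $v_0+v_1$ nor $v_0+v_1+v_2$ can vanish unless $v_0=0$.
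\end{proof}

\section{Products of words and homeomorphisms}\label{sec:consequences}

The first consequence is an analogue of the Waring theorem of Larsen, Shalev, and Tiep \cite{LST}. It allows proper powers.

\begin{corollary}\label{cor:waring}
Let $v_1,v_2$ be nontrivial words. Then $v_1(G)v_2(G)$ contains every element of $G$ whose order is not $2$ or $3$. If $v_1$ is not a proper power, then $v_1(G)v_2(G)=G$.
\end{corollary}

\begin{proof}
Write the two words in disjoint sets of variables. Their product has cyclically reduced length two in the free product of the two free groups, so it is not a proper power. Theorem~\ref{thm:main} gives the first assertion.

For the second, write $v_2=v^m$, where $m\ge1$ and $v$ is not a proper power, and let $f\in G$. Take a loxodromic M\"obius transformation $h$ with attracting point $p$ and repelling point different from $f(p)$. After replacing $h$ by a high power, $fh^m$ maps a small ball about $f(p)$ into its own interior, and so has infinite order. Thus $fh^m\in v_1(G)$ and $h^{-1}\in v(G)$, and $f=(fh^m)(h^{-1})^m$.
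\end{proof}

The smoothness of the target was used in only a few places, each of which has a topological counterpart.

\begin{theorem}\label{thm:homeo}
Let $n\ge3$. A word represents every element of $\Homeo_0(S^n)$ whose order is not $2$ or $3$ if and only if it is not a proper power.
\end{theorem}

\begin{proof}
The argument of Section~\ref{sec:introduction} shows that the map $R\psi_s$ has no $m$th root even among homeomorphisms. For the converse, keep the smooth realization of Proposition~\ref{prop:model}. The proof of Proposition~\ref{prop:target} applies to $f\in\Homeo_0(S^n)$, with conjugations in that group, after three substitutions.
\begin{itemize}
\item A nontrivial homeomorphism of finite order has nowhere dense fixed set, by Newman's theorem \cite{Newman}.
\item The disc theorem holds for orientation-preserving collared topological embeddings, by the stable homeomorphism theorem \cite{Kirby,Quinn}.
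\item For $n\ge3$, one locally flat arc can be moved off another by an arbitrarily small ambient isotopy supported near their intersection \cite{Edwards}. This supplies the moves in Step~2.
\end{itemize}
Thus $f$ is conjugate to $gk_{o^+}$ for a compactly supported homeomorphism $k$ of $\Int B$. By Anderson's classical argument, $k$ is a commutator of such homeomorphisms. Namely, choose $h$ whose forward iterates carry the support of $k$ to disjoint sets shrinking to a point, and put $z=\prod_{j\ge0}h^jkh^{-j}$; then $k=zhz^{-1}h^{-1}$. Lemma~\ref{lem:transport} holds without change for labels in $\Homeo_c(\Int B)$, and it finishes the proof.
\end{proof}

\begin{remark}
The graph $\Sigma$ and the admissible pair $(g,D)$ depend only on $w$ and $n$. The target enters through a conjugation and the labels of the bridges. The restriction on its order comes from strands with two arrows in position $L$. They give orbits of $g$ with three consecutive points in $D$ followed by a point outside $D$, which a map of order two or three cannot have. Our argument does not treat those two orders, the spheres $S^1$ and $S^2$, or other closed manifolds.
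\end{remark}

\end{document}
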